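# Puig's finiteness conjecture for the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every finite 2-group $D$, the 2-blocks of finite groups with defect group $D$ have only finitely many source algebras. For every prime $p$ we prove the same for finite reductive groups of bounded rank in non-defining characteristic.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. Puig's finiteness conjecture [Th, 38.5] says that the blocks of finite groups with a given defect group $D$ have finitely many source algebras, up to isomorphism of interior $D$-algebras. Equivalently, they form finitely many splendid Morita equivalence classes. It implies Donovan's conjecture, which concerns ordinary Morita equivalence.

**Previous results.** Puig's conjecture is known for cyclic $D$ (Linckelmann) and for the Klein four group [CEKL]. It is also known within some families of blocks:

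- $p$-solvable and symmetric groups (Puig);
- alternating groups, double covers and Weyl groups (Kessar);
- families of unipotent blocks of classical groups (Hiss, Kessar);
- principal tame blocks (Koshitani, Lassueur, Sambale).

See [KLTY, §1] for references. That paper, from November 2026, treats dihedral $D$ when $D$ is a Sylow subgroup. For quaternion $D$, the recent classification [EEKLS] is up to Morita equivalence. A proof of Donovan's conjecture has been announced in [OAI]. We do not use it.

**New results.** Write $s(B)$ for the dimension of a source algebra of a block $B$.

**Theorem A.** *For every finite 2-group $D$, there are only finitely many isomorphism classes of source algebras of 2-blocks of finite groups with defect group $D$.*

**Theorem B.** *Fix a prime $p$, a finite $p$-group $D$ and an integer $n$. Let $\mathbf G$ range over the connected reductive groups of rank at most $n$ in positive characteristics other than $p$, and $F$ over their Steinberg endomorphisms. The $p$-blocks of the groups $\mathbf G^F$ with defect group $D$ have finitely many source algebras.*

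Both theorems extend to any algebraically closed field of characteristic $p$ by extension of scalars. They extend to complete discrete valuation rings with such a residue field by [Th, 38.8]. Theorem A uses the classification of finite simple groups. It also shows that the simple modules in 2-blocks with defect group $D$ have finitely many sources. For odd $p$ we claim only Theorem B.

**Method.** Koshitani, Müller and Noeske [KMN] determine the source algebra of a 2-block of $\mathsf{Co}_3$ in two steps. First, Brauer constructions at centralisers control the block modulo projectives. Second, they take a trivial source module with known composition factors and strip the known pieces from its top and bottom, until only the unknown piece is left.

We apply the general idea of the first step to complexes, and our length bound (Lemma 2.4) loosely resembles the second. For each indecomposable trivial source module of a finite reductive group we construct a variety whose cohomology complex contains it. All non-projective terms outside one degree are controlled by induction, and stripping bounds the remaining term (§4). Sections 5 and 6 reduce Theorem A to this result.

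## 2. Preliminaries

We identify blocks with their idempotents, and write $\operatorname{len}$ for composition length. A block of bounded defect has boundedly many irreducible characters and simple modules (Brauer–Feit). We use this and other standard block theory [Li] freely.

### 2.1. It suffices to bound dimensions

The next result is stated without proof in [Th, 38.6]. Our proof uses relative separability, as in [KOW].

**Proposition 2.1.** *There are finitely many source algebras of given dimension with a given defect group $D$.*

*Proof.* A source algebra $A=ikGi$ of $B$ is a permutation $k[D\times D]$-module, so we may fix this module. Let $\mathcal M$ be the affine scheme of associative bimodule maps $A\otimes_{kD}A\to A$. The smooth group $\operatorname{Aut}_{D\times D}(A)$ acts on $\mathcal M$. Source algebras in the same orbit are isomorphic as interior $D$-algebras.

Since $B\in\operatorname{Tr}_D^G((kG)^Di(kG)^D)$, there is an element $\sum x_\nu\otimes y_\nu\in A\otimes_{kD}A$ that commutes with $A$ and satisfies $\sum x_\nu y_\nu=1$. A tangent vector to $\mathcal M$ at $A$ is a relative Hochschild 2-cocycle $f$. Define a $kD$-bimodule map by $g(a)=\sum x_\nu f(y_\nu,a)$. The cocycle identity gives
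$$f(a,a')=ag(a')-g(aa')+g(a)a'.$$
So every tangent vector is tangent to the orbit of $A$, and this orbit is open. There are only finitely many open orbits. ∎

### 2.2. The invariant $\mu$

Let a $p$-group $Q$ act on a finite-dimensional algebra $A$. Call an idempotent $j$ *local* if it is primitive in $A^Q$ and $\operatorname{Br}_Q(j)\ne0$. Put
$$\mu(A,Q)=\max\{\operatorname{len}_A(Aj): j\text{ local}\},$$
with $\max\emptyset=0$.

If $Q$ acts on a group $N$, each local $j\in kN$ lies in a $Q$-stable block. The modules $kNj$ are exactly the indecomposable trivial source $k[N\rtimes Q]$-modules with vertex $Q$.

**Lemma 2.2.** *Let $N\trianglelefteq G$, let $B$ be a block of $G$ with defect group $D$, and let $b$ be the sum of the blocks of $N$ that it covers.*

(a) *$s(B)\le |G:N|\,\mu(kNb,D)^2$.*

(b) *An indecomposable trivial source module in $B$ with vertex $E$, where $E\cap N=1$, has length at most $|G:N|\,\mu(kNb,E)$.*

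(c) *An indecomposable module $X$ in $B$ with source $V$ has length at most $|D|\,s(B)\dim V$.*

*Proof.* (a) Some primitive $j\in(kNb)^D$ has $\operatorname{Br}_D(jB)\neq0$. Then $jB$ has a source idempotent as a summand. Also $jkGj$ is a sum of $|G:N|$ spaces of the form $\operatorname{Hom}_N(kNj,kN\,{}^gj)$.

(b) The module is a summand of $\operatorname{Ind}_{NE}^G(kNj)$ for a local $j$.

(c) Let $i$ be a source idempotent. Then $X$ is a summand of $kGi\otimes_{kD}X_0$ for an indecomposable summand $X_0$ of $iX$. Mackey's formula gives $\dim X_0\le|D|\dim V$, and $\operatorname{len}(kGi)\le s(B)$. ∎

**Lemma 2.3.**

(a) *If $A\to A'$ is a surjection of $Q$-algebras, then $\mu(A',Q)\le\mu(A,Q)$.*

(b) *Let $Q$ act on $N_1\times\dots\times N_t$, permuting the factors and fixing a central idempotent $\bigotimes e_a$. Let $Q_a$ be the stabiliser of $N_a$. Then $\mu(\bigotimes kN_ae_a,Q)\le\prod\mu(kN_ae_a,Q_a)$.*

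(c) *Let $b$ be a $Q$-stable block of $N$, and let $Z\le N$ be a $p$-group central in $N\rtimes Q$. Then $\mu(kNb,Q)\le|Z|\,\mu(k[N/Z]\bar b,Q)$.*

*Proof.* (a) A local idempotent of $A'$ is conjugate to a summand of the image of some primitive $j\in A^Q$. This $j$ is local, because relative traces map to relative traces.

(b) Choose a local $j_a$ for one index $a$ in each orbit. Let $j$ be the tensor product of all their translates. The Brauer quotient of the algebra is the tensor product of the $kC_{N_a}(Q_a)\operatorname{Br}_{Q_a}(e_a)$, taken over the orbits. In it, $\operatorname{Br}_Q(j)$ is the tensor product of Frobenius twists of the $\operatorname{Br}_{Q_a}(j_a)$. Every conjugacy class of primitive idempotents arises in this way. So every local idempotent is conjugate to a summand of such a $j$.

(c) Let $j$ be local, and put $U=kNj$ and $\bar U=U_Z$. It suffices to show that $\bar U$ is indecomposable with vertex $Q$.

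For $R\le Q$, the group $C_N(R)/Z$ is normal of $p$-power index in $C_{N/Z}(R)$, and the Brauer quotient $\bar U(R)$ is induced from $U(R)_Z$. By Green's theorem this induction preserves the number of indecomposable projective summands. So does passing from $U(R)$ to $U(R)_Z$. Indeed, $U(R)$ is $kZ$-free, and projective summands are counted by the action of the socle of the group algebra. By (P1) below, $\bar U$ has one summand with vertex $Q$ and none with a smaller vertex. ∎

### 2.3. Complexes

All complexes have finitely many non-zero terms. A complex is *minimal* if it has no non-zero contractible summand. Each complex has a minimal model in its homotopy class, unique up to isomorphism. A module *occurs in degree $j$* if it is a summand of the $j$-th term of that model. The length of a complex is the sum of the lengths of its terms.

We use three facts about $p$-permutation $kH$-modules. Here $E$ is a $p$-subgroup and $M(E)$ is the Brauer quotient.

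**(P1)** [Br] The indecomposable summands of $M$ with vertex $E$ correspond, with multiplicities, to the indecomposable projective summands of the $k[N_H(E)/E]$-module $M(E)$.

A map between indecomposables with vertex $E$ is invertible if its Brauer quotient at $E$ is. It follows that such a module $U$ occurs in degree $j$ of a complex $X$ exactly as often as $U(E)$ occurs in degree $j$ of $X(E)$.

**(P2)** [Bo] A map is split surjective if all its Brauer quotients are surjective, and dually. So if all the $X(E)$ have cohomology only in degrees $[a,a']$, the minimal model of $X$ lies in those degrees.

**(P3)** [Ri] Let $H$ act on a quasi-projective variety $\mathbf X$ in characteristic $r\ne p$. There is a complex $\Gamma(\mathbf X)$ of $p$-permutation modules, unique up to homotopy, that represents $R\Gamma_c(\mathbf X,k)$ and satisfies $\Gamma(\mathbf X)(E)\simeq\Gamma(\mathbf X^E)$.

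**Lemma 2.4 (stripping).** *Let $X$ be a minimal complex over a self-injective algebra, and let $d\in\mathbb Z$. Then $\operatorname{len}X$ is bounded in terms of:*

- *the number of non-zero terms;*
- *$\operatorname{len}H^*(X)$;*
- *the lengths of the indecomposable projective modules;*
- *the lengths of the non-projective parts of the $X^j$ with $j\ne d$.*

*Proof.* Let $P$ be a maximal projective summand of $X^j$. By minimality, $X^j\to P/\operatorname{rad}P$ kills the boundaries. So $P$ has at most $\operatorname{len}H^j(X)+\operatorname{len}X^{j+1}$ indecomposable summands. Dually, it has at most $\operatorname{len}H^j(X)+\operatorname{len}X^{j-1}$. Working inwards from both ends bounds every $X^j$ with $j\ne d$. Finally,
$$\operatorname{len}X^d\le\operatorname{len}X^{d-1}+\operatorname{len}H^d(X)+\operatorname{len}X^{d+1}.\qquad∎$$

## 3. Uniform bounds on cohomology

Let $\mathbf G$ be connected reductive over $\overline{\mathbb F}_r$, with $r\neq p$. Let $F$ be a Steinberg endomorphism and $b$ a block of $G=\mathbf G^F$. In this section, *bounded* means bounded in terms of $p$, $\dim\mathbf G$ and the defect of $b$.

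Fix an $F$-stable Borel subgroup $\mathbf B=\mathbf T\mathbf U$, with $\mathbf T$ an $F$-stable maximal torus and $W$ the Weyl group. For $w\in W$ put
$$\mathbf Y_w=\{g\mathbf U:g^{-1}F(g)\in\mathbf U\dot w\mathbf U\},\qquad T_w=\mathbf T^{wF},\qquad\Gamma_w=\Gamma(\mathbf Y_w).$$
We may take $\Gamma_w$ to be a complex of $(kG,kT_w)$-bimodules that are projective on each side.

Let $S$ be a simple $kG$-module with projective cover $P_S$. Bonnafé and Rouquier [BR, §8] proved:

**(BR1)** *$P_S$ occurs in some $\Gamma_w$, regarded as a complex of $kG$-modules. If $w$ is Bruhat-minimal with this property, then $P_S$ occurs only in degree $l(w)$.*

Let $l(S)$ be the least length of a $w$ such that $P_S$ occurs in $\Gamma_w$. By (BR1), $l(S)$ can be read from the characters of the $\Gamma_w$. These are integer-valued, so $l(S^*)=l(S)$.

For complexes $X,X'$ of $kG$-modules, one of which has projective terms, put
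$$\langle X,X'\rangle=\dim H^*((X\otimes X')_G).$$

**Lemma 3.1.** *For $v,w\in W$ and a character $\theta:T_v\to k^\times$, the number $\langle\Gamma_w,\Gamma_v\otimes_{kT_v}\theta\rangle$ is bounded in terms of $\dim\mathbf G$.*

*Proof.* We must bound the derived $G$-coinvariants of the compactly supported cohomology of $\mathbf Y_w\times(\mathbf Y_v/T_v)$, with coefficients in the local system defined by $\theta$. Following Deligne and Lusztig, stratify by the relative position $x\in W$ of the two Borel subgroups. Put
$$\mathbf A_x=\mathbf U\dot w\mathbf U\cap\dot x\,\mathbf B\dot v\mathbf B\,F(\dot x)^{-1}.$$
The variety $\{g:g^{-1}F(g)\in\mathbf A_x\}$ is a $G$-torsor over $\mathbf A_x$. Via $g\mapsto(g\mathbf U,g\dot x\mathbf B)$ it is also an affine space bundle over the stratum.

Up to shift, the stratum therefore contributes $H_c^*(\mathbf A_x,\tau^*\mathcal K)$. Here $\tau:\mathbf A_x\to\mathbf T$ is defined by $\dot x^{-1}aF(\dot x)\in\mathbf U\tau(a)\dot v\mathbf U$. The sheaf $\mathcal K$ is a rank one Kummer local system, coming from the Lang isogeny of $vF$.

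Pull back along $(u,u')\mapsto u^{-1}\dot wu'$, which is an affine space bundle $\mathbf U\times\mathbf U\to\mathbf U\dot w\mathbf U$. The preimage of $\mathbf A_x$ is the product of an affine space with the variety of chains $(\mathbf B,\mathbf B_1,\mathbf B_2,{}^w\mathbf B)$ in successive relative positions $x,v,F(x)^{-1}$. After choosing reduced words, these chains are the galleries of a fixed type with fixed ends. Their length $n$ is at most $3\dim\mathbf U$.

As in [De], sort the galleries by the Schubert cells that contain their members. There are at most $2^n$ non-empty pieces. Given one member of a gallery in a piece, the possible preceding members form a point, $\mathbb A^1$ or $\mathbb G_m$. This family is trivial, because a subgroup of $\mathbf U$ acts simply transitively on each cell. So each piece is some $\mathbb G_m^a\times\mathbb A^c$ with $a\le n$.

A morphism from $\mathbb G_m^a\times\mathbb A^c$ to a torus is a translate of a homomorphism on $\mathbb G_m^a$. The pulled-back local system is thus an external product of rank one tame local systems. Its cohomology has dimension at most $2^a$. ∎

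**Proposition 3.2.** *The Cartan invariants of $b$, and the lengths of the modules $bH_c^*(\mathbf Y_w,k)$, are bounded.*

*Proof.* Let $e$ be the sum of $b$ and its dual block, or $b$ itself if it is self-dual. All simple modules below belong to $e$. We prove by induction on $l$:

*For $l(w)\le l$, the minimal model of $e\Gamma_w$ over $kG$ has boundedly many indecomposable summands in its terms. For $l(S)\le l$, the decomposition numbers of $S$ are bounded.*

Let $l(w)=l$. Call $S$ *old* if $l(S)<l$. By induction, the Cartan invariants between old modules are bounded.

*Step 1: $\langle e\Gamma_v,\Gamma_w\rangle$ is bounded if $l(v)<l$.* Put $Z=(e\Gamma_v\otimes\Gamma_w)_G$. This is a complex of projective $kT_v$-modules, with cohomology in a bounded range of degrees.

The action of $kT_v$ on $H^*(Z)$ factors through its image $\Lambda$ in $\operatorname{End}_{K^b(kG)}(e\Gamma_v)$. By induction, $\dim\Lambda$ is bounded. For a character $\theta$ of $\Lambda$, the hyper-Tor spectral sequence gives
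$$\dim\big(H^j(Z)\otimes_{kT_v}\theta\big)\le\dim H^j(Z\otimes_{kT_v}\theta)+\sum_{a\ge2}\dim\operatorname{Tor}^{kT_v}_a(H^{j+a-1}(Z),\theta).$$
The first term is bounded by Lemma 3.1. The abelian group $T_v$ has bounded rank, so $\dim\operatorname{Tor}_a(M,\theta)\le c_a\dim M$ with $c_a$ bounded for each $a$. By descending induction on $j$, each $H^j(Z)$ has boundedly many generators over $\Lambda$. So its dimension is bounded.

*Step 2: $\langle P_S,\Gamma_w\rangle$ is bounded for old $S$.* Use induction on $l(S)$. Choose $v$ of length $l(S)$ such that $P_S$ occurs in $e\Gamma_v$. By (BR1), the terms of the minimal model outside degree $l(v)$ involve only modules $P_{S'}$ with $l(S')<l(S)$. They have boundedly many summands. Step 1 and truncation now bound the pairing of $\Gamma_w$ with the term of degree $l(v)$, which contains $P_S$.

Since $l(S^*)=l(S)$, Step 2 bounds $[H^*(\Gamma_w):S]$ for every old $S$.

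*Step 3.* Let $X$ be the minimal model of $e\Gamma_w$. Outside degree $l$, only old projectives occur. As in Lemma 2.4, the multiplicity of $P_S$ in $X^j$ is at most
$$[H^j(X):S]+\min\big([X^{j-1}:S],[X^{j+1}:S]\big).$$
Working inwards from both ends bounds the multiplicities of the old projectives in all degrees, including degree $l$.

Let $\Pi$ be the sum of the remaining summands of $X^l$. The character of $\Gamma_w$ is the sum $\sum_\theta R_w(\theta)$ of Deligne–Lusztig characters. By disjointness and orthogonality, each irreducible character has multiplicity at most $|W|^2$ in it, in absolute value. Subtracting the old terms bounds the multiplicities in the character of $\Pi$.

This bounds the number of summands of $\Pi$ and their decomposition numbers. Every $P_S$ with $l(S)=l$ is such a summand for some $w$. The induction is complete, and it ends at $l=\dim\mathbf U$. ∎

Now let $\mathbf V$ be the unipotent radical of a parabolic subgroup with an $F$-stable Levi complement $\mathbf L$. Let $\mathbf K$ be a closed connected $F$-stable subgroup with $[\mathbf L,\mathbf L]\le\mathbf K\le\mathbf L$. Put
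$$\mathcal Y(\mathbf G,\mathbf V,\mathbf K)=\{g\in\mathbf G:g^{-1}F(g)\in\mathbf V\mathbf KF(\mathbf V)\}.$$
The group $G$ acts freely on this variety by left multiplication.

Suppose $\mathbf L$ is a torus and $\mathbf K=1$. Then the variety is a $\mathbf V$-torsor over some $\mathbf Y_w$, where
$$l(w)=\dim\mathbf VF(\mathbf V)-\dim\mathbf V.\tag{1}$$
Every $w$ arises in this way.

**Proposition 3.3.** *The module $bH_c^*(\mathcal Y(\mathbf G,\mathbf V,\mathbf K),k)$ has bounded length.*

*Proof.* Choose an $F$-stable Borel subgroup $\mathbf T'\mathbf U_L$ of $\mathbf L$, with $\mathbf T'$ an $F$-stable maximal torus. Put $\mathbf U'=\mathbf V\mathbf U_L$, and let $\mathbf S$ be the torus $\mathbf T'\cap\mathbf K$. The Bruhat decomposition of $\mathbf K$ gives
$$\mathbf V\mathbf KF(\mathbf V)=\bigsqcup_v\mathbf U'\mathbf S\dot vF(\mathbf U').$$
By Lang's theorem for $\mathbf S$, the stratum indexed by $v$ is $\mathcal Y_v\times_A\mathbf S$. Here $A=\mathbf S^{vF}$ and $\mathcal Y_v=\{g:g^{-1}F(g)\in\mathbf U'\dot vF(\mathbf U')\}$, which is a $\mathbf U'$-torsor over some $\mathbf Y_w$. The cohomology complex of the stratum is $R\Gamma_c(\mathcal Y_v)\otimes^L_{kA}R\Gamma_c(\mathbf S)$.

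The complex $R\Gamma_c(\mathbf S)$ is perfect over $kA$, and $A$ acts trivially on its cohomology. So its minimal model involves only the projective cover of $k$. That module occurs $\dim H_c^*(\mathbf S/A,k)=2^{\dim\mathbf S}$ times. Now apply Proposition 3.2. ∎

## 4. Trivial source modules in bounded rank

Let a finite $p$-group $R$ act on $\mathbf G$ by algebraic automorphisms that commute with $F$. The action need not be faithful.

The group $C_{\mathbf G}(R)$ is reductive. If $R$ stabilises $\mathbf L$ and $\mathbf V$, then $C_{\mathbf V}(R)$ is the unipotent radical of a parabolic subgroup of $C_{\mathbf G}(R)^\circ$ with Levi complement $C_{\mathbf L}(R)^\circ$ [BDR, §3.A].

The number of components of $C_{\mathbf G}(R)$ is bounded in terms of $\dim\mathbf G$ and $|R|$. To see this, induction reduces to $R=\langle\sigma\rangle$ of order $p$. Then $\sigma$ stabilises a maximal torus $\mathbf T_0$ such that $(\mathbf T_0^\sigma)^\circ$ is a maximal torus of $\mathbf G^\sigma$ with centraliser $\mathbf T_0$ [DM, 1.8]. A Frattini argument gives the bound $|W|p^{\dim\mathbf T_0}$.

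Suppose $R$ stabilises $\mathbf L$, $\mathbf V$ and $\mathbf K$. Then $H=G\rtimes R$ acts on $\mathcal Y=\mathcal Y(\mathbf G,\mathbf V,\mathbf K)$ by $(x,u)\cdot g=x\,u(g)$.

**Lemma 4.1.** *Let $E\le H$ be a $p$-subgroup with $\mathcal Y^E\ne\emptyset$, and put $\mathbf C=C_{\mathbf G}(E)^\circ$. Then $E\cap G=1$, and $\mathcal Y^E$ is a disjoint union of open and closed subvarieties of the form*
$$C_G(E)\times_{\mathbf C^F}\mathcal Y(\mathbf C,\mathbf V',\mathbf K').$$
*Their number is bounded in terms of $\dim\mathbf G$ and $|R|$.*

*Suppose also that $|E|=|R|$ and that $C_{\mathbf K}(R)$ is finite. Put $\mathbf V_1=C_{\mathbf V}(R)$. Then $\mathbf K'=1$, $\dim\mathbf V'=\dim\mathbf V_1$ and $\dim\mathbf V'F(\mathbf V')=\dim\mathbf V_1F(\mathbf V_1)$.*

*Proof.* Since $G$ acts freely, $E\cap G=1$. Let $R_1$ be the image of $E$ in $R$, and use the subscript 1 for fixed points of $R_1$. A point $g$ is fixed by $E$ exactly when $g^{-1}Eg=R_1$. In that case $g^{-1}F(g)$ is fixed by $R_1$.

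We have
$$(\mathbf V\mathbf KF(\mathbf V))^{R_1}=\mathbf V_1\mathbf K_1F(\mathbf V_1).$$
Indeed, the first factor of a product $vcv'$ is determined modulo $\mathbf V\cap F(\mathbf V)$. By coprime action, an $R_1$-stable coset of this unipotent group contains a fixed point. The other two factors are then unique, and so fixed.

Split $\mathcal Y^E$ according to the component of $\{g:g^{-1}Eg=R_1\}$ that contains $g$, and the component $\mathbf K_1^\circ c$ of $\mathbf K_1$ that contains the middle factor of $g^{-1}F(g)$. This gives boundedly many open and closed pieces. The group $C_G(E)$ permutes them, with stabilisers $\mathbf C^F$.

By Lang's theorem for $cF$ on $\mathbf G_1^\circ$, a non-empty piece contains a point $g$ with $g^{-1}F(g)=c$. The map $x\mapsto xg$ identifies $\mathcal Y(\mathbf C,{}^g\mathbf V_1,{}^g\mathbf K_1^\circ)$ with that piece. The relevant Levi subgroup is ${}^g\mathbf L_1^\circ$. It and ${}^g\mathbf K_1^\circ$ are $F$-stable, because $c$ normalises $\mathbf L_1^\circ$ and $\mathbf K_1^\circ$.

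Finally, $c$ normalises $\mathbf V_1$, so ${}^g\mathbf V_1\,F({}^g\mathbf V_1)=gc\,\mathbf V_1F(\mathbf V_1)\,F(g)^{-1}$. This gives the last assertion. ∎

**Theorem 4.2.** *If $R$ fixes $b$, then $\mu(kGb,R)$ is bounded in terms of $p$, $|R|$, $\dim\mathbf G$ and the defect of $b$.*

*Proof.* We use induction on $|R|$, for all $(\mathbf G,F,b)$ at once. The case $R=1$ is Proposition 3.2.

Let $R\neq1$. The idempotent $b$ is a block of $H$ of bounded defect. Consider its indecomposable trivial source modules with a vertex $E$ such that $E\cap G=1$. If $|E|<|R|$, they have bounded length by induction and Lemma 2.2(b).

Let $\mathcal U$ be the set of those with $|E|=|R|$. For $U\in\mathcal U$, the module $U(E)$ is indecomposable projective for $N_H(E)/E=C_G(E)$. Let $l(U)$ be the least $l(S)$ such that $P_S$ is a summand of its restriction to $C_{\mathbf G}(E)^{\circ F}$. We bound $\operatorname{len}U$ by a second induction, on $l(U)\le\dim\mathbf G$.

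*Step 1: the variety.* Fix $U\in\mathcal U$ and put $l=l(U)$. A vertex of $U$ is a complement to $G$ in $H$, so we may assume that it is $R$. Put $\mathbf C=C_{\mathbf G}(R)^\circ$, and choose $P_S$ realising $l(U)$.

Choose a Borel subgroup $\mathbf T_1\mathbf V_1$ of $\mathbf C$, with $\mathbf T_1$ an $F$-stable maximal torus, such that the length in (1) is $l$ and $P_S$ occurs in $\Gamma(\mathcal Y(\mathbf C,\mathbf V_1,1))$.

Let $\lambda$ be a sufficiently general cocharacter of $\mathbf T_1$ that defines this Borel subgroup. In $\mathbf G$ it defines an $R$-stable parabolic subgroup $\mathbf L\mathbf V$, with $\mathbf L=C_{\mathbf G}(\mathbf T_1)$ and $C_{\mathbf V}(R)=\mathbf V_1$.

Put $\mathbf K=[\mathbf L,\mathbf L]$. The group $C_{\mathbf L}(R)^\circ=\mathbf T_1$ is central in $\mathbf L$, so $C_{\mathbf K}(R)$ is finite. Let $X$ be the minimal model over $kH$ of $b\Gamma(\mathcal Y(\mathbf G,\mathbf V,\mathbf K))$. It lies in degrees $[0,2\dim\mathbf G]$ by (P2) and (P3). Its cohomology has bounded length by Proposition 3.3.

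*Step 2: the summands that lie in $\mathcal U$.* One of the pieces of $\mathcal Y^R$ is induced from $\mathcal Y(\mathbf C,\mathbf V_1,1)$. Induction from a normal subgroup preserves minimality of complexes of projectives. By Clifford theory, $U(R)$ is a summand of the module induced from $P_S$. So $U$ occurs in $X$, by (P1).

Put $d=l+2\dim\mathbf V_1$. Suppose that $U'\in\mathcal U$, with vertex $E$, occurs in a degree $j\ne d$. By Lemma 4.1, $X(E)$ is homotopy equivalent to a summand of a sum of induced Deligne–Lusztig complexes. Each of these has length parameter $l$ and is shifted by $2\dim\mathbf V_1$. So $U'(E)$ is a summand of the module induced from some $P_{S'}$ that occurs outside the middle degree. By (BR1),
$$l(U')\le l(S')<l.$$
Thus every indecomposable summand of $X^j$, for $j\neq d$, has bounded length.

*Step 3: multiplicities.* We claim the following.

*Let $E\ne1$ be a $p$-subgroup with $E\cap G=1$, and let $C_G(E)E\le H'\le N_H(E)$. Then the minimal model $X'$ of $X(E)$ over $k[H'/E]$ has bounded length.*

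Put $C=C_{\mathbf G}(E)^{\circ F}$. It is normal of bounded index in both $H'$ and $C_H(E)$. Every $b$-Brauer pair is conjugate to a subpair of a fixed maximal one. So $\operatorname{Br}_E(b)$ is a sum of boundedly many blocks of bounded defect. It follows that $X'$ involves boundedly many blocks of $C$ and of $H'$, all of bounded defect.

In particular, the summands of the terms of $X'$ have boundedly many conjugacy classes of vertices. Also, $H^*(X')$ has bounded length by Lemma 4.1 and Proposition 3.3.

An indecomposable summand of a term of $X'$ has a vertex $E'/E$ with $E'\cap G=1$. The group $E'/E$ acts on $C_{\mathbf G}(E)^\circ$ and has order less than $|R|$. So the summand has bounded length, by the first induction and Lemma 2.2(b). The same holds for all indecomposable projectives in the blocks involved.

Now use descending induction on $|E|$. If $E'>E$, the claim for $(E',N_{H'}(E'))$ and (P1) bound the number of summands with vertex $E'/E$. So the non-projective parts of all terms of $X'$ have bounded length. Lemma 2.4 proves the claim.

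*Step 4.* Take $H'=N_H(E)$ in the claim. By (P1), the terms of $X$ have boundedly many non-projective summands. By Step 2, those outside degree $d$ have bounded length. Lemma 2.4 bounds $\operatorname{len}X$, and hence $\operatorname{len}U$. The length of $U$ over $kG$ is at most $|R|\operatorname{len}U$. ∎

*Proof of Theorem B.* Let $D$ act on $\mathbf G$ by conjugation. Apply Theorem 4.2, Lemma 2.2(a) with $N=G$, and Proposition 2.1. ∎

## 5. Reduction to quasi-simple groups

From now on $p=2$. The Dade group of a finite 2-group is finitely generated [Pu2], so its torsion subgroup is finite. The *cap* of a class is its indecomposable representative with full vertex.

**Lemma 5.1.** *Let a 2-group $Q$ act on a group $K$ and fix a block $c$ of defect zero, with $\operatorname{Br}_Q(c)\ne0$. Then the Dade $Q$-algebra $kKc$ has torsion class. In particular, $\mu(kKc,Q)$ is bounded in terms of $|Q|$.*

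*Proof.* Let $T/R$ be a Klein four section of $Q$. The Brauer quotient $kC_K(R)\operatorname{Br}_R(c)$ is a matrix algebra. It gives a nilpotent block of $C_K(R)\rtimes(T/R)$ with source algebra $\operatorname{End}_k(V)\otimes k[T/R]$, where $V$ is the cap of this Brauer quotient.

By [CEKL], a source algebra with Klein four defect group is $k[C_2\times C_2]$, $k\mathfrak A_4$ or the principal block of $k\mathfrak A_5$. Hence $V=k$. So the class of $kKc$ vanishes on all Klein four sections.

Any such class is torsion (compare [BT]). Indeed, by induction on $|Q|$, some multiple of it has trivial Brauer quotient at every $R\ne1$, and so is endotrivial. The group of endotrivial modules of an elementary abelian group is generated by $\Omega k$ (Dade). Therefore this multiple has torsion restriction to every elementary abelian subgroup. Restriction to these subgroups has finite kernel [Pu2].

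Finally, $\mu(kKc,Q)$ is the dimension of the cap. ∎

Call a class $\mathcal S$ of non-abelian simple groups *good* if $\mu(kLb,Q)$ is bounded in terms of $|Q|$ and the defect of $b$. Here $L$ is any quasi-simple group with $L/Z(L)\in\mathcal S$, and $Q$ is any 2-group that acts on $L$ and fixes the block $b$. Finite classes are good, and so are finite unions of good classes.

**Theorem 5.2.** *Let $\mathcal S$ be good. For groups $G$ whose non-abelian simple sections all lie in $\mathcal S$, the number $s(B)$ is bounded in terms of the defect of $B$.*

The proof adapts the classical reductions for Donovan's conjecture, in particular [Kü].

*Proof.* Let $D$ be a defect group of $B$, and put $Z_0=O_{2'}(Z(G))$.

*Step 1: two reductions.* If $B$ covers a block of a normal subgroup that is not $G$-stable, pass to its stabiliser. By the Fong–Reynolds theorem this preserves the source algebra.

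Next suppose $Z_0\le K\trianglelefteq G$, and that $B$ covers a $G$-stable block $c$ of $K$ with defect group $Z\le Z(K)$. Then $c$ is nilpotent. Let $P$ be a 2-subgroup of $G$ that is maximal with $\operatorname{Br}_P(c)\neq0$, and let $j\in(kKc)^P$ be local. The Külshammer–Puig theorem ([KP, 1.8, 1.12]; see also [PZ, §3]) gives an isomorphism of interior $P$-algebras
$$jkGj\cong S\otimes k_\alpha L,\qquad\text{restricting to}\qquad jkKj\cong S\otimes kZ.$$
Here $S$ is a Dade $P$-algebra, and $L$ is an extension of $G/K$ by $Z$ with Sylow subgroup $P$.

So $B$ is Morita equivalent to a block $B'$ of a central extension of $L$ by a group of odd order. Let $i'$ be a source idempotent of $B'$ for a defect group contained in $P$. Then $1\otimes i'$ has non-zero Brauer image at that group. We may therefore identify this group with $D$, and a source algebra of $B$ is a corner of $S\otimes i'k_\alpha Li'$.

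Moreover, $S\cong jkKj/J(jkKj)$ is a corner of the defect zero block $k[K/Z]\bar c$. By Lemma 5.1, its class over $D$ is torsion.

Both reductions decrease $|G:Z_0|$, the second unless $K=Z\times Z_0$. Both preserve the hypothesis on simple sections. Repeat them as long as possible.

The original source algebra is then a corner of $\operatorname{End}_k(V)\otimes A'$. Here $A'$ is the final source algebra, and $V$ is a tensor product of modules with torsion class, so its class is torsion. The corner is cut out by a local idempotent, so we may replace $V$ by its cap, which has bounded dimension. We may thus assume that neither reduction applies.

*Step 2: the structure of $G$.* Now $O_{2'}(G)=Z_0$. Let $L_1,\dots,L_t$ be the components of $G$, and let $b_a$ be the block of $L_a$ below $B$. No $b_a$ has a central defect group. Otherwise the product of $Z_0$ with all such components would allow the second reduction. It follows that $2^t\le|D|$.

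Put $N=F^*(G)=O_2(G)Z_0L_1\cdots L_t$, and let $b$ be the block of $N$ covered by $B$. The subgroup that centralises $O_2(G)$ and normalises each $L_a$ has bounded index. Its image in $G/N$ is solvable, because each $\operatorname{Out}(L_a)$ is solvable.

Since all covered blocks are stable, $D$ covers every chief factor of $G$ that is a 2-group. So this solvable normal subgroup of $G/N$ has 2-part at most $|D|$. Take the core of a Hall $2'$-subgroup of it. We obtain $N\le K\trianglelefteq G$ with $|K:N|$ odd and $|G:K|$ bounded.

Let $K_1\trianglelefteq G$ consist of the elements of $K$ that act on $kNb$ by inner automorphisms. We show that $|K:K_1|$ is bounded. Let $P_\gamma$ be a defect pointed group of $b$, and let $i\in\gamma$. Then $K=N\,N_K(P_\gamma)$, and the subgroup $C$ of $N_K(P_\gamma)$ that centralises $P$ has bounded index.

The group $C$ maps to the outer automorphism group of the interior $P$-algebra $ikNi$, with kernel contained in $K_1$. That outer automorphism group embeds in $\operatorname{Hom}(I,k^\times)$, where $I$ is the inertial quotient of $b$ [Pu1, 14.9]. So $|K:K_1|$ is bounded.

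*Step 3.* The homogeneous units of $kK_1b$ that centralise $kNb$ form a central extension of $K_1/N$ by $Z(kNb)^\times$. Put $n=|K_1:N|$. The group $Z(kNb)^\times$ is the product of $k^\times$ and a 2-group, so the extension comes from an extension by the $n$-th roots of unity.

It follows that the elements of order dividing $n^2$ form a finite $G$-stable group $X$ of odd order, which maps onto $K_1/N$. Multiplication gives a surjection of $D$-algebras
$$kO_2(G)\otimes k[Z_0\times X]\otimes\bigotimes_a kL_ab_a\longrightarrow kK_1b.$$
For the first factor, $\mu\le|D|$. Lemma 5.1 bounds $\mu$ for the second factor, and goodness bounds it for each $kL_ab_a$. By Lemma 2.3(a) and (b), $\mu(kK_1b,D)$ is bounded. Lemma 2.2(a) finishes the proof. ∎

## 6. All simple groups are good

We may discard finitely many simple groups. In particular, we discard the sporadic groups, the Tits group, and the groups with exceptional multipliers.

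### 6.1. Characteristic 2 and alternating groups

A 2-block of a quasi-simple group of Lie type in characteristic 2 has defect zero or full defect (Dagger, Humphreys). Lemma 5.1 handles the first case. In the second case the group has bounded order.

For alternating groups, Lemma 2.3(c) reduces us to $L=\mathfrak A_n$ with $n\geq 8$. The group $Q$ acts through $\mathfrak S_n$, so $L\rtimes Q$ has index 2 in $\mathfrak S_n\rtimes Q\cong\mathfrak S_n\times Q$.

Puig's conjecture holds for symmetric groups [Pu3]. So blocks of $\mathfrak S_n\times Q$ of bounded defect have source algebras of bounded dimension. For local $j$, the module induced from $kLj$ to $\mathfrak S_n\times Q$ is indecomposable by Green's theorem. Lemma 2.2(c) bounds its length. Hence this class is good.

### 6.2. Odd characteristic and bounded rank

We first make automorphisms algebraic by restriction of scalars, a device also used in [Ru].

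The universal cover of $L$ is $\mathbf G_0^F$, with $\mathbf G_0$ simple and simply connected. The action of $Q$ lifts to it. Write $F=\gamma\psi^f$, where $\gamma$ is a pinned graph automorphism. Here $\psi$ is the standard Frobenius over $\mathbb F_r$, or the exceptional isogeny for $G_2$ with $r=3$.

Let $\Sigma$ be the group of pinned graph automorphisms that commute with $\gamma$. By [GLS, §2.5],
$$\operatorname{Aut}(\mathbf G_0^F)=\mathbf G_{0,\mathrm{ad}}^F\rtimes\big((\Sigma\times\langle\psi\rangle)/\langle F\rangle\big).$$
Let $m\le|Q|$ be the order of the image of $Q$ in $\langle\psi\rangle/\langle\psi^f\rangle$, and put $F_0=\psi^{f/m}$. On $\mathbf G=\mathbf G_0^m$ define
$$\varphi(x_1,\dots,x_m)=(\gamma x_m,x_1,\dots,x_{m-1}),\qquad F_1=\varphi F_0.$$
The first projection identifies $\mathbf G^{F_1}$ with $\mathbf G_0^F$, and likewise for the adjoint groups. On these fixed points, $\varphi^{-1}$ acts as $F_0$.

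Let $\Sigma$ act coordinatewise. Since $\varphi^m=\gamma$, replacing $F_0$ by $\varphi^{-1}$ respects the relation $\gamma F_0^m=1$. So the action of $Q$ comes from an algebraic action on $\mathbf G$ that commutes with $F_1$. The same construction works with $\mathrm{GL}_n$ in place of $\mathrm{SL}_n$.

If the rank is bounded, so are $|Z(\mathbf G_0^F)|$ and $\dim\mathbf G$. Theorem 4.2 and Lemma 2.3(a) show that *the groups of Lie type in odd characteristic, of any bounded rank, form a good class*.

By the classification and the order formulas, all but finitely many simple groups with $|S|_2\le n$ lie in one such class. Theorem 5.2 therefore gives the following.

**Corollary 6.1.** *For every 2-block $B$ of a finite group $G$, the number $s(B)$ is bounded in terms of $|G|_2$.*

### 6.3. Classical groups of large rank

It remains to treat types $A,B,C,D$ in odd characteristic, with rank at least 9.

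We use Jordan decomposition. Let $s$ be a semisimple element of odd order in $\mathbf G^{*F}$, and let $e_s^{\mathbf G}$ be its Broué–Michel idempotent. Let $\mathbf L\mathbf V$ be a parabolic subgroup, with $\mathbf L$ an $F$-stable Levi subgroup and $s\in\mathbf L^*$. Put
$$\mathbf Y^{\mathbf G}_{\mathbf V}=\{g\mathbf V:g^{-1}F(g)\in\mathbf VF(\mathbf V)\}.$$
This variety is smooth, of pure dimension $d$ say.

**(BR2)** ([BR, §11]; see also [BDR, §7.A].) *If $C_{\mathbf G^*}(s)^\circ\le\mathbf L^*$, then $H_c^*(\mathbf Y^{\mathbf G}_{\mathbf V},k)e_s^{\mathbf L}$ is concentrated in degree $d$. If $C_{\mathbf G^*}(s)\le\mathbf L^*$, this bimodule gives a Morita equivalence between $k\mathbf G^Fe_s^{\mathbf G}$ and $k\mathbf L^Fe_s^{\mathbf L}$.*

Our task is to extend this equivalence to include $Q$, and to bound its source.

*Step 1: set-up.* Take $(\mathbf G,F_1)$ from §6.2, using $\mathrm{GL}_n$ in type $A$, and write $F$ for $F_1$. Central quotients of odd order do not change block algebras. So we may assume $L=[\mathbf G,\mathbf G]^F/Z$, where $Z$ is a $Q$-stable central 2-subgroup. The order of $Z$ need not be bounded.

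Let $N/[\mathbf G,\mathbf G]^F$ be the odd part of the cyclic group $\mathbf G^F/[\mathbf G,\mathbf G]^F$, and put $H=N\rtimes Q$.

Let $j\in kLb$ be local. Then $kLj$ is a summand of the restriction of some indecomposable summand $U$ of $\operatorname{Ind}_{L\rtimes Q}^{H/Z}(kLj)$. This $U$ has trivial source and vertex $Q$. So it belongs to a $Q$-stable block $\tilde b$ of $N/Z$ that covers $b$. The two blocks have the same defect.

Simple modules of $N/Z$ restrict to $L$ without multiplicities, and $b$ has boundedly many simple modules. It therefore suffices to bound $\operatorname{len}U$.

Each $e_s^{\mathbf G}$ is supported on elements of odd order, so it lies in $kN$. Let $e=e_s^{\mathbf G}$ be the one that acts as the identity on $U$. It is $Q$-stable.

In these types, the centraliser of a semisimple element of odd order is a Levi subgroup. Put $\mathbf L^*=C_{\mathbf G^*}(s)$. The central element $s$ of $\mathbf L^*$ gives a character $\theta$ of $(\mathbf L/[\mathbf L,\mathbf L])^F$, of odd order.

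Groups whose components are all of classical type have just one unipotent 2-block [CE, 21.14]. So $e'=e_s^{\mathbf L}$ is the twist of the principal block by $\theta$. It is also a block of full defect of $N'=N\cap\mathbf L^F$.

*Step 2: a stable parabolic subgroup.* Through the norm map, regard $\theta$ as a homomorphism $\tilde\theta:\Lambda\to k^\times$, where $\Lambda$ is the cocharacter lattice of $\mathbf L/[\mathbf L,\mathbf L]$. The equality $\mathbf L^*=C_{\mathbf G^*}(s)$ gives
$$\tilde\theta(\alpha^\vee)\neq1\quad\text{for every root }\alpha\text{ outside }\mathbf L.\tag{2}$$
It also shows that the stabiliser of $\tilde\theta$ in the Weyl group is the Weyl group of $\mathbf L$. Hence $N_{\mathbf G^F}(\mathbf L,\theta)=\mathbf L^F$.

By (2), the pair $(\mathbf L,\theta)$ can be recovered, up to $\mathbf G^F$-conjugacy, from any torus character of odd order in the series of $e$. So $H$ preserves its conjugacy class. Since $\mathbf G^F=N\mathbf L^F$, the group $H'=N_H(\mathbf L,\theta)$ satisfies
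$$H=NH',\qquad N\cap H'=N'.$$

The group $H'$ acts on $\Lambda$ through the 2-group $Q$, so the torsion subgroup of the coinvariants $\Lambda_Q$ is a 2-group. Therefore $\tilde\theta$ factors through $\Lambda_Q/\text{torsion}$. By (2), each coroot outside $\mathbf L$ has non-zero image in this lattice.

Choose a linear form on the lattice that is non-zero on all these images. It is an $H'$-invariant character $\chi$ of $\mathbf L$. The roots with $\langle\chi,\alpha^\vee\rangle>0$ define an $H'$-stable parabolic subgroup $\mathbf L\mathbf V$.

*Step 3: the equivalence.* Put
$$\mathbf H=N[\mathbf G,\mathbf G]\rtimes Q,\qquad\mathbf Y=\mathbf Y^{\mathbf H}_{\mathbf V},\qquad X=\Gamma(\mathbf Y)e',\qquad M=H^d(X).$$
Then $\mathbf H^F=H$, and $H\times H'$ acts on $\mathbf Y$.

A graded bimodule over strongly graded algebras gives a Morita equivalence if and only if its identity component does [Ma]. Apply this first to the $\mathbf G^F/N$-graded bimodule in (BR2), and then to the $Q$-graded bimodule $M$. They have the same identity component. So $kNe$ is Morita equivalent to $kN'e'$, and $M$ gives a Morita equivalence between $kHe$ and $kH'e'$.

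In particular, $e$ is the block of $N$ that lifts $\tilde b$, and its defect groups have order $|N'|_2$. Therefore
$$|H'/Z|_2\text{ is bounded in terms of }|Q|\text{ and the defect of }b.\tag{3}$$
Since $Z$ is central in $\mathbf G$ and normal in $H$, we have $J(kZ)M=MJ(kZ)$. So $U'=M^*\otimes_{kH}U$ is an indecomposable $k[H'/Z]$-module, of the same length as $U$.

*Step 4: local concentration* (compare [BDR, §4]). We claim that for every 2-subgroup $R\le H'$, the cohomology of $X(\Delta R)$ lies only in degree $d_R=\dim\mathbf Y^{\Delta R}$.

By [BDR, §3.A], $\mathbf Y^{\Delta R}$ is open and closed in a variety induced from $\mathbf Y^{\mathbf C}_{C_{\mathbf V}(R)}$, where $\mathbf C=C_{\mathbf G}(R)^\circ$. By Brauer's third main theorem, $\operatorname{Br}_R(e')$ covers only the $\theta$-twist of the principal block of $C_{\mathbf L}(R)^{\circ F}$. By (BR2), it suffices to check (2) for $C_{\mathbf L}(R)^\circ\le\mathbf C$.

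Using a subnormal series of $R$, it is enough to show that (2) passes to the connected fixed points of an involution $\sigma$ that preserves $\mathbf L$, $\mathbf V$ and $\tilde\theta$. Choose a $\sigma$-stable maximal torus inside a $\sigma$-stable Borel subgroup of $\mathbf L$.

Each coroot of the fixed group outside the fixed Levi subgroup has the form $\alpha^\vee$, $\alpha^\vee+\sigma\alpha^\vee$ or $2(\alpha^\vee+\sigma\alpha^\vee)$, with $\alpha$ outside $\mathbf L$ ([DM, 1.8], [BDR, §4.B]). The value of $\tilde\theta$ on it is $\tilde\theta(\alpha^\vee)$ raised to the power 1, 2 or 4. This is not 1, because $\tilde\theta$ has odd order. The claim follows.

*Step 5: the source has order at most 2.* Let $P$ be a Sylow 2-subgroup of $H'$. A 2-subgroup of $H\times H'$ with a fixed point on $\mathbf Y$ is conjugate to a subgroup of $\Delta P$ [BDR, §3.A]. So we may take the terms of $X$ to be relatively $\Delta P$-projective.

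By Step 4, every Brauer quotient of $X\otimes X^*$ has cohomology only in degree 0. By (P2), $M\otimes M^*$ is a summand of $(X\otimes X^*)^0$. It is therefore a relatively $\Delta P$-projective 2-permutation module. Since $M$ is a summand of $M\otimes M^*\otimes M$, it too is relatively $\Delta P$-projective.

Put $\Theta=\operatorname{Res}_{\Delta P}M$. We have just shown that $\Theta\otimes\Theta^*$ is a permutation module.

Let $\mathfrak a$ be the tangent space of $\mathbf Y$ at the $\Delta P$-fixed point $\mathbf V$, regarded as an affine $P$-variety. Since $r$ is odd, $\dim\mathfrak a^R=d_R$ for every $R\le P$. So $\Gamma(\mathfrak a)(R)$ has cohomology $k$, in degree $2d_R$. Hence every Brauer quotient of the $kP$-complex
$$X\otimes X\otimes\Gamma(\mathfrak a)^*$$
has cohomology only in degree 0. By (P2), $\Theta\otimes\Theta$ is also a permutation module.

*Step 6: conclusion.* By relative projectivity, $U'$ is a summand of $\operatorname{Ind}_P^{H'}(\Theta^*\otimes\operatorname{Res}_PU)$. Here $\operatorname{Res}_PU$ is a permutation module. So $U'$ has a source that is a summand of a restriction of $\Theta^*$.

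This source is inflated from a source $V$ of $U'$ over $H'/Z$. By Step 5, both $V\otimes V^*$ and $V\otimes V$ are permutation modules. Thus $V$ is the cap of a class of order at most 2 in the Dade group of its vertex. That vertex has bounded order by (3), so $\dim V$ is bounded.

By (3) and Corollary 6.1, the block of $H'/Z$ that contains $U'$ has a source algebra of bounded dimension. Lemma 2.2(c) now bounds $\operatorname{len}U'=\operatorname{len}U$. So the classical groups form a good class.

*Proof of Theorem A.* By the classification and §§6.1–6.3, the class of all non-abelian simple groups is good. Theorem 5.2 bounds $s(B)$ in terms of $|D|$. Proposition 2.1 then gives finitely many source algebras. ∎
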